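\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}

\newcommand{\p}{{\mathbb P}}
\renewcommand{\a}{{\mathbb A}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\ff}{{\mathbf F}}
\renewcommand{\o}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\gm}{{\mathbb G}_m}
\newcommand{\ga}{{\mathbb G}_a}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\bir}{\operatorname{Bir}}
\newcommand{\lie}{\operatorname{Lie}}
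\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\sym}{\operatorname{Sym}}

\begin{document}

\title[Maximal subgroups of $\bir(\p^3)$ in characteristic $p$]{Maximal subgroups of the space Cremona group in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of any characteristic $p>0$. We list the maximal connected algebraic subgroups of $\operatorname{Bir}({\mathbb P}^3_k)$ up to conjugacy, and prove that every connected algebraic subgroup lies in one of them.

Unlike in characteristic 0, the maximal subgroups with a dense orbit have moduli.
\end{abstract}

\maketitle

The maximal connected algebraic subgroups of the complex Cremona group $\bir(\p^3)$ were announced by Enriques and Fano \cite{EF} and determined by Umemura; see \cite{Ume}. Blanc, Fanelli and Terpereau recovered most of the list over any algebraically closed field of characteristic 0, using the minimal model program \cite{BFT1,BFT2}. In that setting every connected algebraic subgroup lies in a maximal one. The analogous statement fails for $\p^n$ when $n\geq 4$ \cite{FFZ,Kol}.

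In characteristic $p>0$ the strongest results are those of Blanc and Terpereau \cite{BT}. For $p\geq 3$ they find the $\p^1$-bundles over rational surfaces whose connected automorphism group is maximal among those of $\p^1$-bundles. They pose the classification inside $\bir(\p^3)$ as the next problem, and point out that neither equivariant resolution nor an equivariant Sarkisov program is available \cite[Sec.1.5]{BT}.

We solve this problem for every $p$, including $p=2$. The proof works with open orbits and needs neither tool. From \cite{Kol} we use three techniques: fibering a variety by the orbits of a normal unipotent subgroup, regularizing the action on the resulting ruling, and twisting by invariant divisors.

The base field $k$ is algebraically closed of characteristic $p>0$. The letters $q,q',q_a,Q$ denote powers of $p$, possibly 1. For an integer $a>0$ let $[a]$ be the largest power of $p$ dividing $a$, and set $[0]=\infty$. Automorphism groups carry their reduced structure.

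\begin{defn}\label{adm}
Give $x,y,z$ the degrees $1,1,n$, where $n\geq 1$. Fix $A\geq 0$ and $q\leq n[A]$. We call
$$
\Phi=\textstyle\sum_{a}\lambda_a z^a(xy)^{q-q_a},\qquad \lambda_a\in k,\quad \lambda_A=1,
$$
{\it admissible} if the sum runs over those $0\leq a\leq A$ for which $q_a:=q-\frac n2(A-a)$ is a power of $p$. If $p=2$, $A$ is even, and $n=2^i-2^j+1$ with $i>j\geq 2$, then the polynomial obtained from $\Phi$ by substituting $z^2+(xy)^n$ for $z^2$ is also called admissible. We regard $n$ and $q$ as part of the datum $\Phi$.

Give $u,v$ the degree $d:=nA-q$ and set
$$
X_\Phi:=\bigl\{\Phi(x,y,z)=x^qv-y^qu,\ (x,y)\neq (0,0)\bigr\}/\gm .
$$
A graded automorphism of $k[x,y,z,u,v]$ is {\it triangular} if it preserves the subspaces $\langle x,y\rangle$, $k[x,y,z]$ and $k[x,y,z]+\langle u,v\rangle$. Those that preserve $X_\Phi$ induce an algebraic group of automorphisms of $X_\Phi$. Let $G_\Phi$ be its identity component.
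\end{defn}

Let $T$ be the diagonal torus of $\SL_2$ or $\PGL_2$. Let $D_N\subset \SL_2$ be the subgroup scheme generated by $\mu_N\subset T$ and $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, where $N$ is even if $p$ is odd.

\begin{thm}\label{main}
Every connected algebraic subgroup of $\bir(\p^3_k)$ is contained in a maximal one. Up to conjugacy, the maximal ones are the following.
\begin{enumerate}
\item $\aut^\circ \p(1,1,a,b)$ for $1\leq a\leq b$.
\item $\aut^\circ\bigl(\p^1\times\p(1,1,a)\bigr)$ for $a\geq 1$, and $\aut^\circ(\p^1\times\p^1\times\p^1)$.
\item $\aut^\circ\p_{\p^1\times\p^1}\bigl(\o\oplus\o(a,b)\bigr)$ for $a\geq b\geq 1$ or $a\geq -b\geq 2$.
\item $\aut^\circ$ of the smooth quadric $\cQ\subset \p^4$, and of $\Fl_q:=(\sum x_i^qy_i=0)\subset\p^2\times\p^2$.
\item The image of $\SL_2$ in $\bir(\SL_2/\Gamma)$, where $\Gamma$ is binary octahedral and $p\geq 5$; or binary icosahedral and $p\neq 2,5$; or $\Gamma=D_N$, where $N\neq 1,3,6$ and $N$ is not of the form $2q$ or $4q$.
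\item $\PGL_2$ acting on $(\PGL_2/T\times C)/(\z/2)$. Here $C$ is a smooth projective curve of genus $\geq 1$ with an involution whose quotient is $\p^1$, and $\z/2=N(T)/T$ acts on both factors.
\item $G_\Phi$ for admissible $\Phi$ with $A\geq 2$, except when $(n,q,\Phi)$ is $(1,1,z^2)$ or $(1,q,z^q)$.
\end{enumerate}
The only conjugacies among these come from isomorphisms of curves with involution in (6), and from triangular automorphisms that map $X_\Phi$ to $X_{\Phi'}$ in (7).
\end{thm}

Setting all powers of $p$ equal to 1 gives back Umemura's list. For $p\geq 3$, the varieties $\Fl_q$, $\SL_2/D_N$ and $X_\Phi$ are birational to $\p^1$-bundles of \cite[Thm.D]{BT}. The conditions $q\leq n[A]$ and $N\neq 2q,4q$ already appear there. Thus Section~\ref{sec.bundles} overlaps with \cite{BT} when $p\geq 3$, though our proofs do not use that paper. What is new is maximality in $\bir(\p^3)$, the completeness of the list, and the classification for $p=2$.

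In characteristic 0 there are only countably many conjugacy classes of maximal subgroups with a dense orbit. The next result confirms an expectation of \cite[Sec.1.5]{BT}.

\begin{cor}
For every $p$ there are families of arbitrarily large dimension of pairwise non-conjugate maximal connected algebraic subgroups of $\bir(\p^3_k)$ with a dense orbit.
\end{cor}

Proof. Take $n=1$, $q=p^r$ with $r\geq 1$, and $\Phi=(xy)^q\sum_{i=0}^r\lambda_i(z^2/xy)^{p^i}$ with all $\lambda_i\neq 0$. The orbit is dense by (\ref{trans}). By (\ref{Yn}), $\SL_2$ and the translations of $z$ fix $\Phi$ modulo $(x^q,y^q)$. So the only identifications are $\lambda_i\mapsto st^{p^i}\lambda_i$ for $s,t\in k^*$, and $r-1$ moduli remain. \qed

\begin{exmp}
Let $p=2$. Then $z^2+xy=x^2v+y^2u$ is a conic bundle over $\a^2$ without rational sections, and $G_\Phi\cong\ga^2\rtimes\SL_2$ is maximal. For $p\neq 2$, such conic bundles admit only torus actions \cite[Thm.C]{BFT2}. The simplest new example coming from the substitution in (\ref{adm}) is $z^2+(xy)^5=x^8v+y^8u$.
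\end{exmp}

\section{Affine line bundles}\label{sec.bundles}

\begin{say}[Conventions]\label{conv}
Algebraic groups are smooth. Stabilizers and normalizers $N(\ )$ are subgroup schemes. We let $X$ be a rational threefold and $G\subset\bir(X)$ a connected algebraic subgroup, acting with trivial scheme-theoretic kernel. Then $G$ is linear \cite[Prop.B]{BFT2}, and we may assume that it acts regularly \cite{Wei}.

We call $G$ {\it standard} if it is conjugate to a subgroup of a group listed in Theorem~\ref{main}. Sections \ref{sec.bundles}--\ref{sec.ss} show that every $G$ is standard. We use the following facts.
\begin{enumerate}
\item For a connected algebraic subgroup $H$, set $K=k(X)^H$. The generic orbit $X_K$ is a smooth homogeneous space of $H_K$ with function field $k(X)$, and the normalizer of $H$ acts on it. A homogeneous space of a split solvable $K$-group is isomorphic to $\a^r\times\gm^s$, with $s=0$ if the group is unipotent \cite{Ros1,Ros2}.
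\item If $k(X)$ is separable over a subfield $K\supset k$ of transcendence degree 1 or 2, then $K$ is rational (L\"uroth, Castelnuovo, Zariski). Connected algebraic subgroups of $\bir(\p^2)$ act regularly on $\p^2$ or on a Hirzebruch surface $\F_n$; see \cite{Fong}. So $G$ is standard if it acts on the product of a surface and a curve, preserving both projections.
\end{enumerate}
Applying (1) to a Borel subgroup shows that the varieties in (\ref{main}.5--6) are rational.
\end{say}

\begin{say}[Twisting]\label{twist}
Let $G$ act on an $\a^1$-bundle over a smooth surface $Y$ with $\o(Y)=k$. The bundle is a torsor $X_\xi$ under a line bundle $L$, and $G$ preserves its class $\xi\in H^1(Y,L)$ up to scalars. If $D=(s=0)$ is a $G$-stable effective divisor, then $G$ also acts on the torsor with class $s\xi\in H^1(Y,L(D))$. The two agree over $Y\setminus D$, so we may replace $\xi$ by $s\xi$.
\end{say}

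\begin{say}[The surfaces $Y_n$]\label{Yn}
Set $S=k[x,y,z]$ and $P_n=k[x,y]_n$. Let $Y_n=\{(x,y,z):(x,y)\neq (0,0)\}/\gm$ be the complement of the negative section in $\F_n$. The graded automorphisms of $S$ that preserve $\langle x,y\rangle$ form the group $\cA=P_n\rtimes(\GL_2\times\gm)$, where $f\in P_n$ acts by $z\mapsto z+f$. We have $\aut^\circ\F_n=\cA/\gm$.

The monomials $x^{-i}y^{-j}z^a$ with $i,j\geq 1$ form a basis of $\bigoplus_mH^1(Y_n,\o(m))$. Put $c_i=(xy)^{-i}$. The map $h\mapsto hc_q$ embeds $S/(x^q,y^q)$ in this space, equivariantly for $P_n\rtimes\SL_2$. So $c_q$ is $\SL_2$-invariant. No other $c_i$ is invariant: $y\mapsto y+tx$ multiplies $c_i$ by $(1+tx/y)^{-i}$, and $(1+\tau)^i\equiv 1 \bmod \tau^i$ only if $i$ is a power of $p$.

The projection $X_\Phi\to Y_n$ is the torsor under $\o(m)$ with class $\Phi c_q\neq 0$, where $m:=nA-2q$. If $\gamma\in\cA$ preserves this class up to a scalar, then $\gamma\Phi\equiv c\Phi\bmod(x^q,y^q)$. So $\gamma$ extends to a triangular automorphism preserving $X_\Phi$. The automorphisms over $Y_n$ are $(u,v)\mapsto(u+x^qs,v+y^qs)$ for $s\in S_m$. Thus $G_\Phi$ contains every connected group that acts on the bundle $X_\Phi\to Y_n$ and acts on $Y_n$ through $\cA$.

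Let $Q$ be the largest power of $p$ with $Q\leq n$, and set $W=P_n\cap(x^Q,y^Q)$. Call $z^ac_{q'}$ {\it good} if $q'\leq n[a]$, or equivalently $q'\leq Q[a]$. A good term is fixed by $\SL_2$. It is also fixed by $W$, since $f^{[a]}$ divides $(z+f)^a-z^a$.

In (\ref{adm}) every $z^ac_{q_a}$ is good. Indeed, $n(A-a)=2(q-q_a)$ gives $n[A-a]\geq q_a$, and $[a]\geq\min([A],[A-a])$.
\end{say}

\begin{lem}\label{two}
Let $p=2$, let $n\leq 2Q-2$ be odd, and set $Z=z^2+(xy)^n$. The congruence
$$
g\bigl((xy)^n\bigr)\equiv(xy)^n+f_g^2 \mod (x^{2Q},y^{2Q})
\eqno{(\ref{two}.1)}
$$
has a solution $f_g\in P_n$ for every $g\in\SL_2$ iff $n=2^i-2^j+1$ with $i>j\geq 2$.

If it does, and $z^ac_{q'}$ is good with $a$ even, then $\eta=Z^{a/2}c_{q'}$ is fixed by $T$ and $W$, and $g\eta=\eta(z+f_g)$.
\end{lem}

Proof. Write $n=2r+1$. Note that $g(xy)-xy$ is a square. Comparing the monomials with odd exponents, (\ref{two}.1) is solvable iff $g((xy)^r)\equiv(xy)^r\bmod(x^Q,y^Q)$. This holds for all $g$ iff $c_{Q-r}$ is invariant, that is, iff $Q-r$ is a power of 2. Since $Q\leq n\leq 2Q-2$, this is the stated condition. The rest holds because $q'\leq 2Q[a/2]$, so $\eta$ depends only on $Z$ modulo $(x^{2Q},y^{2Q})$. \qed

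\begin{lem}\label{trans}
Let $\Phi$ be admissible with $A\geq 1$. Then $G_\Phi$ is transitive on $X_\Phi$. If $m<0$, then $q=QA$ and $\Phi=z^A+\varphi(x,y)$.
\end{lem}

Proof. By (\ref{Yn}) and (\ref{two}), the stabilizer of $\Phi c_q$ contains $W$ and maps onto $\SL_2$. So $G_\Phi$ is transitive on $Y_n$. If $m\geq 0$, then $S_m$ is transitive on the fibers.

Let $m<0$. A term with $a>0$ satisfies $na<2q_a\leq 2Q[a]$. Hence $a=[a]$ and $q_a=Qa$. Then $m=(n-2Q)a$ determines $a$, so $a=A$. The translation by $x^Qf_1-y^Qf_2\in W$ lifts to $(u,v)\mapsto(u+f_2^A,v+f_1^A)$. These maps are transitive on the fibers of $X_\Phi\to\p^1$, on which $(u,v)$ is injective. \qed

\begin{prop}\label{classes}
Let $G$ act on $X_\xi\to Y_n$, where $0\neq\xi\in H^1(Y_n,\o(m))$. Assume that it acts on $Y_n$ through a non-solvable subgroup of $\aut^\circ\F_n$. Then $G$ is conjugate to a subgroup of $G_\Phi$ for some admissible $\Phi$.
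\end{prop}

Proof. Take the preimage of that subgroup in $\cA$, and let $\cG$ be generated by its connected unipotent subgroups. Then $\cG$ lies in $P_n\rtimes\SL_2$, maps onto $\SL_2$, and fixes $\xi$. So for each $g\in\SL_2$ there is an $f_g\in P_n$ with
$$
g\xi=\xi(z+f_g).
\eqno{(\ref{classes}.1)}
$$
After conjugation $T\subset\cG$, and then $\xi=\sum_a\lambda_az^ac_{d_a}$ with $2d_a=na-m$. For any $T$-invariant class satisfying (\ref{classes}.1), the leading coefficient in $z$ is $\SL_2$-invariant. So its leading $d_a$ is a power of $p$.

\smallskip
{\it Case 1: $\cG\cap P_n$ is infinite.} The group $\cG\cap P_n$ is $\SL_2$-stable, so it contains a nontrivial connected subgroup fixed by a maximal unipotent subgroup of $\SL_2$. Hence it contains $kx^n$. The coefficient of $t^{[a]}z^{a-[a]}$ in $\xi(z+tx^n)-\xi=0$ gives
$$
d_a\leq n[a]\quad\mbox{whenever}\quad\lambda_a\neq 0.
\eqno{(\ref{classes}.2)}
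$$
If $\xi$ is $\SL_2$-invariant, then it is a sum of good terms, and we are done.

Otherwise let $b$ be the largest exponent such that the $z^b$-coefficient of $\xi(z+f)$ depends on $f\in P_n$. By (\ref{classes}.1) the terms with $a>b$ are invariant, hence good. The $z^b$-coefficient of $\xi(z+f)-\xi$ is
$$
\textstyle\sum_{a>b}\lambda_a\binom{a}{a-b}f^{a-b}c_{d_a}.
$$
A nonzero summand requires $[a]\mid a-b$ and $n(a-b)\leq 2d_a-2<2Q[a]$. Since $Q\leq n$ and $d_a$ is a power of $p$, this forces $a-b=[a]$ and $d_a=Q[a]$. Then $nb-m=(2Q-n)[a]$ determines $a$.

So the sum equals $\lambda f^ec_{Qe}$, where $\lambda\neq 0$ and $e$ is a power of $p$. It vanishes iff $f\in W$, and $W\neq P_n$ gives $n\leq 2Q-2$. The $z^b$-coefficient of $\xi$ itself is $\mu(xy)^{ne/2}c_{Qe}$, with $\mu=0$ if $ne$ is odd. If $n$ is even, we translate $z$ by a multiple of $(xy)^{n/2}$ to get $\mu=0$. This keeps $T$ and $kx^n$ inside $\cG$.

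If $\mu=0$, then (\ref{classes}.1) gives $f_g\in W$. Remove the good terms from $\xi$. The remainder still satisfies (\ref{classes}.1--2), so its leading term would be good. Hence the remainder is 0, and we are done.

If $\mu\neq 0$, then $n$ is odd, $p=2$ and $e\geq 2$. All exponents $a$ have the parity of $b+e$, so they are even. Rescale $z$ so that $\mu=\lambda$. The $z^b$-coefficient of (\ref{classes}.1) then gives (\ref{two}.1). The leading term $\lambda_az^ac_{d_a}$ of $\xi$ is good. By (\ref{two}), the class $\xi-\lambda_aZ^{a/2}c_{d_a}$ is again fixed by $T$ and $kx^n$, and satisfies (\ref{classes}.1). By induction on the degree in $z$, $\xi$ is a multiple of $\Phi c_q$, with $\Phi$ admissible of the second kind.

\smallskip
{\it Case 2: $\cG\cap P_n$ is finite.} Now $\dim\cG=3$, and $T$ has one fixed point over each of its two fixed points in $\p^1$. If $\cG$ were transitive, then $Y_n$ would be a finite image of $\cG/T$, hence affine. But $Y_n$ contains a complete curve.

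So there is a 1-dimensional orbit $C\cong\p^1$, and it maps bijectively to the base. It contains the $T$-fixed points, so it is unique and $G$-stable. Its equation is $z^e+\nu(xy)^{ne/2}$, where $e$ is a power of $p$. If $e=1$, we may assume that $C=(z=0)$. If $e>1$, irreducibility forces $p=e=2$ and $n$ odd, and smoothness forces $n=1$.

If $C=(z=0)$, then $\cG=\SL_2$, so every $d_a$ is a power of $p$. Let $z^Ac_q$ be the leading term. Twist by a power of $z$ so that $q\mid A$. The new class is a multiple of $\Phi c_q$ with $\Phi$ admissible.

It remains to treat $p=2$, $n=1$, with $\cG$ fixing $Z=z^2+xy$. If $m$ is even, subtracting leading terms gives $\xi=\sum\lambda'_aZ^{a/2}c_{q_a}$. Twist by a power of $Z$ so that the leading term satisfies $2q\mid A$. Then $2q_a\mid a$ for all $a$, so $Z^{a/2}c_{q_a}=z^ac_{q_a}$, and these terms are good.

If $m$ is odd, write $\xi=z\sum_jZ^j\eta_j$, where each $\eta_j$ is a multiple of some $c_i$. Since $\SL_2$ does not fix $Z$, some element of $\cG$ sends $z$ to $z+f$ with $f\neq 0$. The elements $Z^j,zZ^j$ form a $k[x,y]$-basis of $S$, so invariance gives $f\eta_j=0$. Thus $\eta_j\in kc_1$, and $\xi$ is a multiple of a good term $z^ac_1$. \qed

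\section{Ruled groups}

We call $G$ {\it ruled} if $k(X)=K(w)$, where the subfield $K$ and the subspace $K+Kw$ are $G$-stable. The next lemma is a variant of the regularization results of \cite[Sec.3]{Kol}.

\begin{lem}\label{reg}
Let $k(Y)\subset k(X)$ be $G$-stable, where $Y$ is smooth, projective, of dimension $\leq 2$, and $G$ acts regularly on $Y$. Let $E_\eta\subset k(X)$ be a $G$-stable, finite dimensional $k(Y)$-subspace containing $1$. Then there is a $G$-stable locally free subsheaf $E\subset E_\eta$ of full rank with $E\cap k(Y)=\o_Y$.
\end{lem}

Proof. Choose a normal model $X$ with an equivariant morphism $\pi:X\to Y$. The elements of $E_\eta$ have poles along only finitely many divisors dominating $Y$. These are $G$-stable, and we remove them. Then $\pi_*\o_X\cap E_\eta$ is a $G$-linearized quasi-coherent sheaf with generic stalk $E_\eta$. It is the union of its coherent $G$-subsheaves. Choose one of full rank, take its double dual $E$, and tensor with the inverse of $E\cap k(Y)$. \qed

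\begin{prop}\label{ruled}
Every ruled $G$ is standard.
\end{prop}

Proof. By (\ref{conv}.2) we may take $K=k(Y)$, where $G$ acts on $Y=\p^2$ or $\F_n$. If it has a fixed point on $\p^2$, we use $\F_1$ instead. Apply (\ref{reg}) to $K+Kw$. The quotient $E/\o_Y$ is invertible outside a finite set $\Sigma$ of fixed points. So $G$ acts on a torsor $X_\xi$ over $Y\setminus\Sigma$ that is birational to $X$. If $Y=\F_n$ with $n\geq 1$, we may restrict to $Y_n$ whenever convenient.

\smallskip
{\it Step 1: $\xi=0$.} The action extends over $\Sigma$, so $G$ acts by fiberwise affine maps on a line bundle $L$ over $\p^2$, $Y_n$ or $\p^1\times\p^1$. If $H^0(L)=0$, then the zero section is $G$-stable, and we may replace $L$ by $L^{-1}$.

Over $\p^2$ and $Y_n$ we may thus assume that $L=\o(m)$ with $m\geq 0$. If $m>0$, then $G$ acts on $\p(1,1,1,m)$ or $\p(1,1,n,m)$. If $m=0$, then (\ref{conv}.2) applies.

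Over $\p^1\times\p^1$ we may assume that $L=\o(a,b)$ with $a\geq|b|$. If $b=0$, then (\ref{conv}.2) applies. If $b=-1$, the complement of the zero section is open in $\p(1,1,a,a)$, and $G$ acts linearly on the coordinates. The other cases are (\ref{main}.3).

\smallskip
{\it Step 2: there is a $G$-stable ample divisor $D=(s=0)$ containing $\Sigma$.} Since $Y\setminus D$ is affine, $s^r\xi=0$ for $r\gg 0$. So (\ref{twist}) reduces us to Step 1. Such a $D$ exists if the image of $G$ in $\aut Y$ is solvable, by Borel's fixed point theorem.

From now on the image is not solvable. Then $G$ has no fixed point on $Y$, and $\Sigma=\emptyset$. We may assume that $\xi\neq 0$, which excludes $Y=\p^2$.

\smallskip
{\it Step 3: $Y=\p^1\times\p^1$.} If the image of $G$ contains neither factor $\PGL_2$, then it projects bijectively to both, and its closed orbit is an ample curve. So we may assume that it contains $\PGL_2\times 1$. By the K\"unneth formula and (\ref{Yn}), there are two possibilities for $\xi\in H^1(\o(a,b))$.

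In the first, $a=0$ and $\xi$ is pulled back from the second factor. Then $X_\xi$ is the product of $\p^1$ and a surface, and $G$ preserves both projections.

In the second, $a=-2q$ and $\xi=c_q\otimes\varphi$ with $\varphi\in H^0(\o(b))$. Then $X_\xi=(\varphi=x^qv-y^qu)$, and $u,v$ span the fiberwise affine sections of $\o(-q,b)$. So $G$ acts on $(u{:}v)$, and $X_\xi$ is equivariantly birational to $Y\times\p^1$.

\smallskip
{\it Step 4: $Y=\F_n$ with $n\geq 1$.} By Step 1 and (\ref{classes}) we may assume that $G=G_\Phi$. It remains to check the cases omitted from (\ref{main}.7).

If $A=0$, then $d<0$, so $G$ acts on $(u{:}v)$, and $X_\Phi$ is open in $Y_n\times\p^1$. If $A=1$, then $0\leq d<n$ and we eliminate $z$. So $G$ acts on $\p(1,1,d,d)$ if $d>0$, and on $\p^1\times\p^2$ if $d=0$. For $(1,1,z^2)$ the closure of $X_\Phi$ in $\p^4$ is $\cQ$. For $(1,q,z^q)$ its closure in $\p^2\times\p^2$ is $\Fl_q$. In both cases $G$ acts on the closure. \qed

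\section{Groups with nontrivial radical}

\begin{prop}\label{rad}
If $G$ is not semisimple, then it is standard.
\end{prop}

Proof. Suppose first that $G$ has a central $\gm$. Its generic orbit is $\operatorname{Spec}K[w^{\pm1}]$, and $G$ preserves the weight space $Kw$. So $G$ is ruled.

Otherwise let $V$ be a minimal nontrivial connected normal unipotent subgroup. A connected unipotent group with an action of a connected group has an invariant filtration whose quotients are vector groups with linear action \cite{McN,Ste}. So $V$ is a $G$-module. By (\ref{conv}.1) its generic orbit is $\a^r_K$.

If $r=1$, then $G$ preserves $K[w]$, hence $K+Kw$, and $G$ is ruled. If $r=3$, then $V$ is simply transitive, and $G$ acts on $X=V$ by affine maps. So $G\subset\PGL_4$.

Let $r=2$. Then $K=k(t)$, and $G$ acts semilinearly on $K[w_1,w_2]$ by maps of bounded degree. We use the classical argument with the tree of the Jung--van der Kulk theorem \cite{vdK}. Its vertices are the subrings $K[w_1']$ and the subspaces $K+Kw'_1+Kw'_2$, where $(w'_1,w'_2)$ runs over all coordinate systems. The length of an automorphism in the amalgam is bounded in terms of its degree. So $G$ has bounded orbits on the tree, and fixes a vertex.

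If $G$ preserves $K[w'_1]$, then it is ruled over $K(w'_1)$. Otherwise, by (\ref{reg}), it acts on a torsor under a rank 2 vector bundle $M$ on $\p^1$. If $M$ has a $G$-stable line subbundle, then $G$ is again ruled. Such a subbundle exists if $M$ is not of the form $\o(a)^{2}$, or if $V$ acts nontrivially on $M$.

In the remaining case $V$ acts by translations, so $H^0(M)\neq 0$ and $a\geq 0$. The torsor is trivial, and $G$ acts on $\p(1,1,a,a)$ if $a>0$ and on $\p^1\times\p^2$ if $a=0$. \qed

\section{Semisimple groups}\label{sec.ss}

In $\SL_2$ or $\PGL_2$, let $B=TU$ be the upper triangular subgroup, and let $B'$ be the normalizer of $\lie U$. The quotient by $B'$ is $\p^1$. Complete classifications related to the next lemma are in \cite{Knop,GT}.

\begin{lem}\label{sub}
Let $G_1$ be $\SL_2$ or $\PGL_2$ over an algebraically closed field of characteristic $p$. Let $H\subset G_1$ be a subgroup scheme with $\lie H\neq 0$ that contains no nontrivial normal subgroup scheme of $G_1$. Then, up to conjugacy, either
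\begin{enumerate}
\item $\lie H=\lie T$ and $N(H)\subset N(T)$, or
\item $\lie H\supset\lie U$ and $N(H)\subset B'$.
\end{enumerate}
We have $B'=B$ unless $p=2$ and $G_1=\PGL_2$. In that case $B'$ normalizes $U$, it acts linearly on $U/\alpha_2$, and $B'/U\cong\alpha_2\rtimes\gm$. If $\lie H=\lie B$, then $N(H)\subset B$.
\end{lem}

Proof. $N(H)$ normalizes $\lie H$, and $\lie H$ contains no nonzero $G_1$-stable $p$-subalgebra.

For odd $p$, the nonzero proper subalgebras are conjugate to $\lie T$, $\lie U$ or $\lie B$. Computing Lie algebras shows that their normalizers are smooth, hence equal to $N(T)$, $B$ and $B$.

For $p=2$ and $G_1=\SL_2$, the identity matrix $I$ is not in $\lie H$. Since $h^2=\det(h)I$, all elements $h\in\lie H$ are nilpotent. So $\lie H$ is conjugate to $\lie U$, whose normalizer is $B$.

For $p=2$ and $G_1=\PGL_2$, the classes of traceless matrices form a 2-dimensional stable $p$-subalgebra $\mathfrak n$. If $\lie H\cap\mathfrak n=0$, then $\lie H$ is spanned by a matrix of trace 1, so it is conjugate to $\lie T$. Otherwise $\lie H\cap\mathfrak n$ is conjugate to $\lie U$, and $N(H)\subset B'$.

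Here $B'$ consists of the matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $c^2=0$. Such a matrix, of determinant $\Delta$, acts on $U$ by $s\mapsto a^2s/(\Delta+acs)$. This is linear on $s^2$. The normalizers of $\lie T$ and $\lie B$ are again smooth. \qed

\begin{prop}\label{ss}
If $G$ is semisimple, then it is standard.
\end{prop}

Proof. Let $G_1$ be a simple factor of $G$, and $G_2$ the product of the others. Set $K=k(X)^{G_1}$. The generic orbit $X_K$ becomes $G_1/H$ over $\bar K$, where $H$ contains no nontrivial normal subgroup scheme. The $K$-form is twisted by $N(H)/H$.

\smallskip
{\it Step 1: two reductions.} Suppose that $\dim G_1/H\leq 2$, and that $H=N(H)$ is defined over $k$. Then $X$ is birational to a product of $G_1/H$ with another variety, and $G_2$ acts only on the latter. So $G$ is standard by (\ref{conv}.2). In particular we may assume that no simple factor has 1-dimensional orbits.

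Suppose that $G_1$ has a dense orbit and $G_2\neq 1$. Then $G_2$ acts freely on this orbit, hence simply transitively. So $X$ is $\SL_2\subset\cQ$ or $\PGL_2\subset\p^3$, and $G$ acts by left and right translations. Thus we may assume that $G=G_1$ whenever $G_1$ has a dense orbit.

\smallskip
{\it Step 2: $G_1$ has rank $\geq 2$.} The rank is at most 3. Comparing numbers of roots and orders of Weyl groups, every proper connected reductive subgroup has codimension $\geq 4$. By the Borel--Tits theorem, $H':=(H_{\rm red})^\circ$ lies in a proper parabolic subgroup $P$ of codimension $\leq 3$. So either $H'$ is parabolic, or $G_1$ has type $A_2$, $P$ is maximal and $H'=[P,P]$.

In type $A$, parabolic subgroup schemes are intersections of maximal parabolic subgroups thickened by Frobenius kernels \cite{Wen}. A projective homogeneous variety of Picard rank 1 is a quotient by a reduced parabolic subgroup, except for a fivefold of type $G_2$ \cite[Thm.1]{Mac}. So if $H'$ is parabolic, then $G_1/H$ is $\p^2$, $\p^3$, $\cQ$ or $\Fl_q$, and $G$ is standard.

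Let $H'=[P,P]$. Let $\pm\alpha$ be the roots of the Levi factor of $P$, and $\beta,\alpha+\beta$ those of its unipotent radical. The cocharacter $\alpha^\vee$ is regular and lies in $H$. By \cite[2.1.8]{CGP}, near the identity $H$ is the product of its intersections with the maximal torus and with the two maximal unipotent subgroups defined by $\pm\alpha^\vee$. Each of these two has only one root subgroup outside $H'$, namely $U_{-\beta}$ or $U_{-\alpha-\beta}$.

If $H$ met one of them nontrivially, then $\lie H$ would contain that root vector, and by the reflection in $\alpha$ all root vectors. These generate a stable $p$-subalgebra, which is impossible. So $H^\circ\subset P$. The points of $H$ normalize $H'$, hence $H\subset P$. Now $X\to G/P$ is a torsor under $P/H\cong\gm$, and $G$ is ruled.

\smallskip
{\it Step 3: $G_1$ has rank 1 and 2-dimensional orbits.} Here $K=k(t)$, and (\ref{sub}) applies. If $H=N(T)$, use Step 1.

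If $H=T$, then $X$ is birational to $(G_1/T\times C)/(\z/2)$ for a separable, possibly split, double cover $C\to\p^1$. The group $G_2$ preserves the curve of $T$-fixed points, so its orbits have dimension $\leq 1$. Thus $G=G_1$. If the cover is split, use (\ref{conv}.2). If $C$ is rational, the involution commutes with a $\gm$ or $\ga$. This group acts on $X$ and commutes with $G$, so (\ref{rad}) applies. Otherwise we are in (\ref{main}.6).

Now assume (\ref{sub}.2). If $N(H)\subset B$, then $G_1/H\to G_1/B$ descends to $X_K$. It sends a point to the unique fixed point of its stabilizer, so it is $G_2$-invariant. Its fiber over the base point is a curve homogeneous under $B_K$, hence $\a^1_K$ or ${\mathbb G}_{m,K}$. As $G_1\to G_1/B$ is Zariski locally trivial, $G$ is ruled over $K(G_1/B)$.

This leaves $p=2$, $G_1=\PGL_2$ and $\lie H\neq\lie B$. Then $H$ contains no torus, so $H\supset U$. The finite group $H/U\subset\alpha_2\rtimes\gm$ meets $\alpha_2$ trivially, so it is some $\mu_r$. Let $\alpha_2\rtimes\gm$ act on $\a^1$ by affine maps. If $r>1$, then $\mu_r$ has a unique fixed point $s_0$, which $N(H)$ also fixes. If $s_0=0$, then $N(H)\subset B$. Otherwise we may take $s_0=1$. Its stabilizer is isomorphic to $\mu_2$, so $H=N(H)$ and Step 1 applies.

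Finally let $H=U$. Then $G_1/U$ is the cone $(\det=0)\subset\mathfrak{sl}_2$ minus its vertex. The group $N(U)/U=\alpha_2\rtimes\gm$ acts on it by $h\mapsto\lambda h+\epsilon I$. So its $K$-forms are the smooth loci of the surfaces $(\det=f)$, where $f\in K$ is taken modulo $f\mapsto\lambda^2f+\mu^2$. As $K=K^2+K^2t$, we may take $f=0$ or $f=t$. For $f=0$ the map to $G_1/B$ is defined over $K$, and $G$ is ruled as before.

For $f=t$, $X$ is birational to $\cQ=(b^2+ac=a'c')$ with $t=a'/c'$. Here $G_1$ acts by conjugation on $\left(\begin{smallmatrix}b&a\\c&b\end{smallmatrix}\right)$. A second copy of $\PGL_2$ acts by conjugation on $\left(\begin{smallmatrix}b&a'\\c'&b\end{smallmatrix}\right)$. It commutes with $G_1$ and induces every $k$-automorphism of $K$. The centralizer of $G_1$ in $\bir(X)$ acts faithfully on $K$, because $\lambda^2t+\mu^2=t$ forces $(\lambda,\mu)=(1,0)$. So the centralizer is this second copy, and $G\subset\aut^\circ\cQ$.

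\smallskip
{\it Step 4: $G$ has rank 1 and $X=G/H$ with $H$ finite.} Suppose that $H\subset B$, or that (\ref{sub}.2) holds. Then $H$ normalizes $U$ and acts linearly on $U/(U\cap H)\cong\ga$. So $X\to G/UH$ is an $\a^1$-bundle, and $G$ is ruled.

Suppose that $H\subset N(T)$ and $H\not\subset T$. Then $X=\SL_2/D_N$, and we must treat the values of $N$ omitted from (\ref{main}.5). The stabilizer of $xy\in\p^2=\p(\sym^2k^2)$ is $N(T)$, and $T$ has weights $\pm2$ on the tangent plane. Let $\SL_2$ act on $\p^1$ through the $q$-power Frobenius. Then the dense orbit in $\p^2\times\p^1$ is $\SL_2/D_{2q}$. Also, $\Fl_q$ is the $q$-power Frobenius pull-back of $\p(T_{\p^2})\to\p^2$, so its dense orbit is $\SL_2/D_{4q}$.

For $p\geq 5$, $\SL_2/D_6$ is the orbit of $x^3+y^3$ in $\p^3$. For $p=3$ we have $6=2q$. For $p=2$, the group $D_1$ lies in a Borel subgroup, while $N=3,6$ give $H=G(\ff_2)$, which we treat next.

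In all remaining cases $H$ is reduced, by (\ref{sub}). We apply Dickson's classification; see \cite{Fab}. The image of $H$ in $\PGL_2$ is conjugate to $\PSL_2(\ff_q)$ or $\PGL_2(\ff_q)$, or it is $A_4$ or $S_4$ with $p\geq 5$, or $A_5$ with $p\neq 2,5$. The last three are unique up to conjugacy.

In the first two cases $X$ is $\SL_2/\SL_2(\ff_q)$ or $\PGL_2/\PGL_2(\ff_q)$. The Lang map identifies it with $\SL_2\subset\cQ$ or $\PGL_2\subset\p^3$, and $G$ acts by two-sided translations. For $A_4$, $X$ is the orbit of $x^4+xy^3$, which is dense in the invariant quadric of $\p(\sym^4k^2)$. The groups $S_4$ and $A_5$ are in (\ref{main}.5). \qed

\section{Proof of Theorem~\ref{main}}

By (\ref{rad}) and (\ref{ss}) every $G$ is standard. It remains to show that each listed group $G$ is maximal, and to find the conjugacies.

Let $G\subset G'$. We may assume that $G'$ is conjugate to a listed group. From now on $X$ and $X'$ denote the dense orbits, when they exist. Then $X$ is an open subset of $X'$. Conjugate groups have isomorphic dense orbits.

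\begin{lem}\label{cox}
If $\o(X)=k$, then $X'\setminus X$ has codimension $\geq 2$. Hence every element of $G'$ lifts to a degree preserving automorphism of the Cox ring of $X$.
\end{lem}

Proof. Let $D\subset X'\setminus X$ be a prime divisor. Since $G'$ is transitive, $gD\neq D$ for some $g\in G'$. Since $G'$ is connected and linear, $gD\sim D$. A function with divisor $gD-D$ is regular and nonconstant on $X$, a contradiction. So $X$ and $X'$ have the same Cox ring, and $G'$ acts trivially on the Picard group. \qed

\begin{say}[Families (1)--(4)]
In (4) the orbit $X$ is complete, so $X'=X$ and $G'=G$.

In (1) and (2), $X$ is the complement of a subset of codimension $\geq 2$ in the given toric variety. So its Cox ring is the usual polynomial ring \cite{Cox}. In (3) with $b\geq 1$, $X$ is the total space of $\o(a,b)$. The Cox ring is polynomial, with degrees $(1,0),(1,0),(0,1),(0,1),(a,b)$. In (3) with $b\leq -2$, $X$ is the complement of the zero section. The Cox ring is polynomial, with degrees $(1,0),(1,0),(0,1),(0,1)$ in $\z^2/\z(a,b)$.

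In each case $\o(X)=k$, and every degree preserving automorphism defines an element of $G$. In the last case this holds because $a,-b\geq 2$, so such an automorphism is linear in each pair of variables. Thus $G'=G$ by (\ref{cox}).

The graded Cox rings distinguish all members of (1)--(4). In particular, they are not polynomial in (4).
\end{say}

\begin{say}[Family (7) with $d>0$]
Put $F=\Phi-x^qv+y^qu$. By (\ref{trans}), $X=X_\Phi$. Its Picard group is generated by $\o(1)$. The locus $x=y=0$ has codimension 2 in the hypersurface $F=0$, so the Cox ring is
$$
R=k[x,y,z,u,v]/(F).
$$
All of this holds for $d=0$ as well. The ring $R$ is not polynomial and $X$ is not complete, so (7) is disjoint from (1)--(4).

For $d>0$ we have $\o(X)=k$. By (\ref{cox}), both maximality and the claim about conjugacy follow once we show that every graded isomorphism $\sigma$ between two such rings is triangular.

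As $A\geq 2$, $F$ has no linear term. So $\sigma$ lifts to a graded automorphism of the polynomial ring, with $\sigma F=cF'$. In particular $n,d,A,q$ are the same on both sides. We first show that $\sigma$ preserves $S=k[x,y,z]$.

If $q=1$, then $d=nA-1>n$ because $(n,A)\neq(1,2)$, and the claim is clear. If $q>1$, the singular locus of $F=0$ is $x=y=z=0$, so $\sigma$ preserves the ideal $(x,y,z)$. If $d\geq n$, the elements of degree $\leq n$ in this ideal lie in $S$, and we are done.

Let $d<n$. Then $\sigma$ preserves $\langle x,y\rangle$, and $\sigma z=\lambda z+h$ with $h\in k[x,y,u,v]$. Also $m=2d-nA<0$. By (\ref{trans}), $q=QA$ and $\Phi=z^A+\varphi(x,y)$, and likewise for $\Phi'$. Reducing $\sigma F=cF'$ modulo $(x^q,y^q)$ gives $h^A\in S+(x^q,y^q)$. So any monomial of $h$ that involves $u$ or $v$ lies in $(x^Q,y^Q)$. Its degree is at least $Q+d=Q+(n-Q)A$. This exceeds $n$, since $d>0$ and $A\geq 2$. Hence $h\in S$.

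By degree, $\sigma u,\sigma v\in S+\langle u,v\rangle$. The terms of $\sigma F=cF'$ that are linear in $u,v$ now give $\langle(\sigma x)^q,(\sigma y)^q\rangle=\langle x^q,y^q\rangle$. So $\sigma$ preserves $\langle x,y\rangle$, and it is triangular.
\end{say}

\begin{say}[Family (7) with $d=0$]
Here $nA=q$ and $\Phi=z^A+\mu(xy)^{q/2}$, with $\mu=0$ unless $p=2$. If $n$ is even we absorb $\mu$ into $z$. So the normal forms are $\Phi=z^{q/n}$ with $1<n<q$, and $\Phi=z^q+(xy)^{q/2}$ with $n=1$, $p=2$. We compare them with the excluded form $\Phi=z^q$, $n=1$.

In all three cases $\o(X)=k[u,v]$, and $X\to\a^2$ is proper. The ranks of the graded pieces of $R$ over $k[u,v]$ determine $n$ and $q$. For $n=1$, the geometric generic fiber has multiplicity $q/2$ or $q$ in the two cases. So $X$ determines the normal form, which settles the conjugacies.

Since $\dim G>3$, $G'$ is not in (5) or (6). If $X'\setminus X$ contains no divisor, then $\o(X')=k[u,v]$. So $G'$ is also in (7) with $d=0$. Properness gives $X'=X$. The normal forms then agree, so $\dim G'=\dim G$ and $G'=G$.

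Otherwise let $D$ be the divisorial part of $X'\setminus X$. Properness gives $X=X'\setminus D$. As $X$ has no nonconstant units, $\pic X'$ has rank $\geq 2$. So $X'$ is in (2), or in (3) with $b\geq 1$, or it is some $\Fl_{q'}$.

The divisor $D$ is base point free, and has degree 0 on the fibers of $X\to\a^2$. On these varieties, such a divisor is pulled back by a projection to a factor or a product of factors; in (3), to one of the two copies of $\p^1$. Since $\o(X)$ has transcendence degree 2, there are two possibilities.

Either $X\to\a^2$ is generically a $\p^1$-bundle. This is impossible, because every divisor on $X$ has degree divisible by $A\geq 2$ on the generic fiber. Or $X$ is the preimage of $\a^2\subset\p^2$ under the second projection of $\Fl_{q'}$. Then $X$ has the excluded normal form, again a contradiction.
\end{say}

\begin{say}[Family (6)]
The $T$-fixed points in the general orbits form a curve birational to $C$, on which $N(T)/T$ induces the involution. This settles the conjugacies.

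If $G'\neq G$, then $\dim G'>3$, so $G'$ has a dense orbit $X'$. It contains the general $G$-orbits, so some component of $(X')^T$ is birational to $C$. But each component of $(X')^T$ is an orbit of the connected centralizer of $T$ in $G'$, hence unirational. This contradicts $g(C)\geq 1$.
\end{say}

\begin{say}[Family (5)]\label{five}
The groups $\Gamma$ in (5) are pairwise non-conjugate, and all have $\lie\Gamma\subset\lie T$. Assume that $G'\neq G$, so that $G'$ is in (1)--(4) or (7). We need two observations.

\smallskip
(\ref{five}.1) {\it There is no nonconstant equivariant map $X\to\p^1$.}

The action on $\p^1$ would be through a $q$-power Frobenius, and $\Gamma$ would fix a point. This is impossible for the octahedral and icosahedral groups. For $D_N$ we have $N\nmid 2q$. So $\mu_N$ fixes only $0$ and $\infty$, and $D_N$ interchanges them.

\smallskip
(\ref{five}.2) {\it $X$ is not the dense orbit in $\Fl_q$, nor in an equivariant $\a^1$-bundle over $\p^2$.}

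Suppose that it is, and let $H\supset\Gamma$ be the stabilizer of the image in $\p^2$ of the base point. For $\Fl_q$ we use the first projection. The two root vectors are independent in the tangent space of $X$, so they cannot both act trivially on $\p^2$. Hence the kernel of the action on $\p^2$ is central. By (\ref{sub}) and (\ref{five}.1), $H$ is conjugate to $N(T)$.

The torus of $H$ acts nontrivially on the fiber. For an $\a^1$-bundle this gives a character of $N(T)$ that is nontrivial on $T$, which is impossible. For $\Fl_q$ the torus has weights $\pm2$ on the tangent plane of $\p^2$, hence weight $4q$ on the fiber. So $\Gamma$ is conjugate to $D_{4q}$, which is excluded.

\smallskip
By (\ref{five}.1--2), $X'$ is $\p^3$ or $\cQ$. Let $M\subset H^0(X',\o(1))$ be a simple $\SL_2$-submodule of minimal dimension. We go through the possibilities given by Steinberg's tensor product theorem. If $X'=\cQ$ and $p$ is odd, then $M^\perp$ is also a submodule, so $\dim M\neq 3,4$.

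If $\dim M=1$, then $X$ lies in the complement of a stable hyperplane section. This complement is $\a^3$ or $\SL_2$. Both are factorial, and $X$ is affine without nonconstant units, so $X$ equals it. On $\a^3$ the action is affine and $T$ has a fixed point, which is impossible. On $\SL_2$ the action is $h\mapsto\rho_1(g)h\rho_2(g)^{-1}$, where up to conjugation each $\rho_i$ is trivial or a power of Frobenius. As $\lie\Gamma\subset\lie T$, the stabilizer is trivial or $\SL_2(\ff_q)$. Neither occurs in (5); note that $\SL_2(\ff_2)\cong D_3$.

If $\dim M=2$, we contradict (\ref{five}.1). If $\dim M=3$, then $p$ is odd and $X'=\p^3$ has a fixed point. Projection from it contradicts (\ref{five}.2).

If $\dim M=4$, then $M$ is a Frobenius twist of $\sym^3k^2$ with $p\geq 5$, or of $k^2\otimes(k^2)^{(q)}$ with $q>1$. The map $X\to\p(M^*)$ has degree $\leq 2$, and degree 1 if $p$ is odd. A nontrivial twist would make the degree at least $p^2$, since $\lie\Gamma\subset\lie T$. So $\Gamma$ has index $\leq 2$ in $D_6$ or in the preimage of $\PGL_2(\ff_q)$, with index 1 for odd $p$. For odd $p$ these groups are not in (5). For $p=2$ we have $\Gamma=D_N$, which forces $q=2$ and $N\in\{3,6\}$.

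If $\dim M=5$, then $p\geq 5$ and $M$ is a Frobenius twist of $\sym^4k^2$. So $\cQ$ is the invariant quadric, and $\Gamma(k)$ is binary tetrahedral. This is not in (5).

Thus $G'=G$, and the proof of Theorem~\ref{main} is complete. \qed
\end{say}

\end{document}
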